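# The Bessel expansion and sums of Kloosterman sums on GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Buttcane's Bessel expansion and arithmetic Kuznetsov formula from $SL_3(\mathbb Z)$ to $GL(n)$ for every $n$. For log-concave moduli, we bound smooth sums of long-element Kloosterman sums with an exponent below $2/n$. Square-root cancellation in each term would give $1/2$. For $n=3$ we remove the two extra terms from Buttcane's unconditional bound and obtain the exponent $5/14$ for all sizes of the moduli.

## 1. Introduction

### 1.1 Notation

Let $n\ge2$, $G=PGL_n(\mathbb R)$ and $\mathbf K=PO(n)$. Let $U,\bar U$ be the upper and lower unipotent groups, $Y$ the diagonal group, and $Y^+$ its identity component. Let $w$ be the antidiagonal permutation matrix, and put $\Omega=UYwU$. Write
$$y=\operatorname{diag}(y_1\cdots y_{n-1},\dots,y_1,1),\qquad \delta(y)=\prod|y_i|^{i(n-i)},$$
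$$d^\times y=\prod\frac{dy_i}{|y_i|},\qquad dy=\delta(y)^{-1}d^\times y.$$
The Haar measure is $dg=du\,dy\,du'$ for $g=uywu'$. Put $e(x)=e^{2\pi ix}$, $\psi(u)=e(\sum u_{i,i+1})$, and $\psi_m(u)=\psi(mum^{-1})$ for $m\in Y$.

Let $\Gamma$ be the image in $G$ of a congruence subgroup of $GL_n(\mathbb Z)$ containing $U_{\mathbb Z}=U(\mathbb Z)$. Fix $m,l\in(\mathbb Z\setminus0)^{n-1}\subset Y$. The long-element Kloosterman sum is
$$S(m,l;t)=\sum_{utwu'\in U_{\mathbb Z}\backslash\Gamma/U_{\mathbb Z}}\psi_m(u)\psi_l(u').$$
It is empty unless $t=\varepsilon t(c)$, where $\varepsilon\in\{\pm1\}^{n-1}$, $c\in\mathbb N^{n-1}$ and
$$t(c)=\operatorname{diag}(1/c_{n-1},\,c_{n-1}/c_{n-2},\dots,c_2/c_1,\,c_1).$$
With $c_0=c_n=1$, we have $t(c)_i=c_{i-1}c_{i+1}/c_i^2$ and $\delta^{1/2}(t(c))=(c_1\cdots c_{n-1})^{-1}$.

For a fixed $\varepsilon$, write $S(c)=S(m,l;\varepsilon t(c))$. For $h\in C_c^\infty(\mathbb R_{>0}^{n-1})$ and $C_i\ge1$, put
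$$\Sigma_h(C)=\sum_c\frac{S(c)}{c_1\cdots c_{n-1}}\,h\Big(\frac{c_1}{C_1},\dots,\frac{c_{n-1}}{C_{n-1}}\Big),\qquad D=C_1\cdots C_{n-1}.$$

A *generic* representation $\pi$ means an irreducible unitary representation with a Whittaker model. We write $\mathcal W(\pi)$ for its smooth $\psi$-Whittaker model, with the inner product fixed in §2, and $\lambda_\pi$ for its Casimir eigenvalue. The Sobolev norm of order $d$ in a unitary representation is $\|\cdot\|_d$. Unless quantified, $d$ and $A$ are large constants depending only on $n$, and they may change from line to line.

A generic $\pi$ is parabolically induced from $\bigotimes\sigma_i|\det|^{x_i}$, with $\sigma_i$ tempered and $x_i$ real. Let $\theta$ bound all the $|x_i|$ in the generic spectrum of $L^2(\Gamma\backslash G)$. One may take $\theta=\frac12-\frac1{n^2+1}$, by Luo–Rudnick–Sarnak and Müller–Speh [MS]. For $n=2,3,4$ one may take $\theta=\frac7{64},\frac5{14},\frac9{22}$ respectively [KS, BBr].

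### 1.2 Previous results

For $SL_3(\mathbb Z)$, Buttcane [B1, Theorems 1 and 2] proved the Bessel expansion and the arithmetic Kuznetsov formula. He deduced [B1, Theorem 4] that
$$\Sigma_h(C)\ll D^\epsilon\Big(D^\theta+\frac{C_2}{C_1^2}+\frac{C_1}{C_2^2}\Big).\tag{1}$$
When $C_2>C_1^5$, this is no better than the bound $D^{1/2+\epsilon}$ that follows from Stevens' estimate [St]
$$S(c_1,c_2)\ll_{m,l,\epsilon}(c_1c_2)^{1/2+\epsilon}\gcd(c_1,c_2)^{1/2}.\tag{2}$$
The treatment of distant moduli is Problem 1 of [B1].

For general $n$, the existence of the Bessel kernels (the Interchange of Integrals Conjecture) and the Bessel expansion are conjectured in [B2]. The kernels exist for $n=4$ by [B3]. Kim [Ki] gives integral representations for them in all ranks, conditionally on their existence as Whittaker integrals.

Related statements are known in terms of Bessel *distributions*. These are Baruch's regularity theorem on $\Omega$ [Ba1], the local Kuznetsov formula of Beuzart-Plessis [BP, §2], and the soft global formulas of Ye [Y] and Jana [J].

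For $n\ge4$, the only bounds for $\Sigma_h$ that I know are termwise. Counting gives $D^{1+\epsilon}$ [DR], and the bounds of Blomer–Man [BMa] and Linn [L] save a small power of $D$.

### 1.3 New results

**Theorem 1.** For each generic $\pi$ there is a real-analytic function $K_\pi$ on $Y$ with the following properties. On compact sets, $K_\pi\ll(1+|\lambda_\pi|)^A$ uniformly in $\pi$.

(a) *Kernel formula.* Let $W=\int W_\pi\,d\nu(\pi)$, where $\nu$ is a positive measure on the generic dual, $W_\pi\in\mathcal W(\pi)$, and $\int\|W_\pi\|_d\,d\nu<\infty$ for all $d$. Then
$$\int_UW(ywug)\overline{\psi(u)}\,du=\int K_\pi(y)W_\pi(g)\,d\nu(\pi)$$
whenever the left side converges absolutely and locally uniformly in $y$.

(b) *Bessel expansion.* Let $\mu$ be Harish-Chandra's Plancherel measure for $dg$. For $f\in C_c^\infty(Y)$ and every $y\in Y$,
$$f(y)=\int K_\pi(y)\Big(\int_Yf(y')\overline{K_\pi(y')}\,dy'\Big)d\mu(\pi),$$
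and the outer integral converges absolutely.

A regularized form of (a), equation (9) below, needs no convergence hypothesis on the $U$-integral and characterizes each $K_\pi$. For $n=3$ and tempered $\pi$, part (a) is Buttcane's definition of $K^d_{w_l}$.

Let $L^2(\Gamma\backslash G)=\int^\oplus\varpi\,d\varpi$ be Langlands' decomposition into irreducible spaces of automorphic forms. For generic $\varpi$, fix an equivariant isometry $\varphi\mapsto W_\varphi$ onto $\mathcal W(\varpi)$. By uniqueness of Whittaker models there are numbers $\rho_\varpi(m)$ with
$$\int_{U_{\mathbb Z}\backslash U}\varphi(ug)\overline{\psi_m(u)}\,du=\rho_\varpi(m)\,\delta^{-1/2}(m)\,W_\varphi(mg).\tag{3}$$

**Theorem 2 (arithmetic Kuznetsov formula).** For $f\in C_c^\infty(Y)$,
$$\sum_{t=\varepsilon t(c)}\frac{S(m,l;t)}{c_1\cdots c_{n-1}}f(mt\,wl^{-1}w)=\int_{\rm generic}\overline{\rho_\varpi(m)}\rho_\varpi(l)\Big(\int_Y\delta^{1/2}f\,\overline{K_\varpi}\,dy\Big)d\varpi.$$
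The sum runs over all $\varepsilon$ and $c$, and the outer integral converges absolutely.

At full level, Rankin–Selberg theory expresses $\overline{\rho_\varpi(m)}\rho_\varpi(l)$ through Hecke eigenvalues and adjoint $L$-values, as in [B1]. We do not need this conversion.

**Theorem 3.** Suppose $C_i^2\ge C_{i-1}C_{i+1}$ for $1\le i<n$, where $C_0=C_n=1$. Then
$$\Sigma_h(C)\ll_{\Gamma,m,l,h}\big(C_{\lfloor n/2\rfloor}C_{\lceil n/2\rceil}\big)^\theta(\log2D)^A\le D^{2\theta/\lceil n/2\rceil}(\log 2D)^A.$$

Unconditionally, the exponent of $D$ is $9/22$ for $n=4$ and less than $2/n$ for every $n$. It therefore tends to the Linnik–Selberg exponent $0$ as $n\to\infty$.

**Theorem 4.** Let $n=3$ and $\Gamma=SL_3(\mathbb Z)$.

(a) For $q\in\mathbb N$, $C\ge\sqrt q$, and $h$ in a bounded subset of $C_c^\infty(\mathbb R_{>0})$,
$$\sum_c\frac{S(q,c)}{qc}h\Big(\frac cC\Big)\ll_{m,l,\epsilon}C^\epsilon q^{1/2}\Big(1+\frac{C^2}{q^7}\Big)^{7/64}.$$

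(b) For all $C_1,C_2\ge1$,
$$\Sigma_h(C)\ll_{m,l,h,\epsilon}D^{\max(\theta,1/3)+\epsilon}.$$
In particular, $\Sigma_h(C)\ll D^{5/14+\epsilon}$ unconditionally.

Thus, with the best known value of $\theta$, the last two terms of (1) can be deleted.

**Corollary 5.** For $SL_3(\mathbb Z)$ and every $\varepsilon$, the unweighted Kloosterman zeta function $\sum_cS(c)c_1^{-1-z_1}c_2^{-1-z_2}$ continues holomorphically to $\operatorname{Re}z_1,\operatorname{Re}z_2>5/14$. Moreover, there is $\eta>0$ such that, for all $C_1,C_2\ge1$,
$$\sum_{c_1\le C_1,\ c_2\le C_2}\frac{S(c)}{c_1c_2}\ll(C_1C_2)^{1/2-\eta}.$$

We do not treat other Weyl elements, or moduli that are not log-concave when $n\ge4$. Buttcane's bound (1) is used only in Theorem 4(b) and its corollary.

## 2. Proof of Theorem 1

### 2.1 Fourier inversion along $U$

For $0\le k<n$, embed $G_k=GL_k(\mathbb R)$ in the upper left corner, and let $U_k=U\cap G_k$. For $\xi\in\mathbb R^k$, let $h_\xi$ be the $k\times k$ identity matrix with its last row $e_k$ replaced by $\xi$. Normalize the invariant measures on $U_k\backslash G_k$ inductively by
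$$dh=|\det h|^{-1}dh'\,d\xi,\qquad h=h'h_\xi,\quad h'\in U_{k-1}\backslash G_{k-1}.$$
For $W,W'\in\mathcal W(\pi)$, put
$$I_k(W,W')=\int_{U_k\backslash G_k}W(h)\overline{W'(h)}\,|\det h|^{k+1-n}dh.$$
Thus $I_0(W,W')=W(1)\overline{W'(1)}$. By Jacquet–Shalika [JS] and Baruch [Ba2], $I_{n-1}$ converges and is a $G$-invariant inner product. We take it as the inner product on $\mathcal W(\pi)$.

Fix a Schwartz function $\alpha$ on $\mathbb R$ with $\alpha(0)=1$ and compactly supported Fourier transform. Define
$$\int_U^*\Phi(u)\,du=\lim_{R_2\to\infty}\cdots\lim_{R_n\to\infty}\int_U\Phi(u)\prod_{i<j}\alpha(u_{ij}/R_j)\,du.$$
For integrable $\Phi$ this is the ordinary integral. The next lemma is a uniform version of an identity of Lapid and Mao [LM, §4].

**Lemma 6.** Uniformly in generic $\pi$, we have $|W(1)|\ll\|W\|_d$. Also
$$\int_U^*\langle\pi(u)W,W'\rangle\overline{\psi(u)}\,du=W(1)\overline{W'(1)}.\tag{4}$$
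In (4), $\int^*$ commutes with summation or integration over any family of triples $(\pi,W,W')$ on which $\|W\|_d\|W'\|_d$ is integrable.

*Proof.* By the choice of measures,
$$I_k(W,W')=\int_{\mathbb R^k}J(\xi)\,d\xi,\qquad J(\xi)=|\xi_k|^{k-n}I_{k-1}(\pi(h_\xi)W,\pi(h_\xi)W').$$
We first use this with $W=W'$, when all integrands are nonnegative.

Apply Sobolev's inequality to $\xi\mapsto W(h'h_\xi)$ on the ball $B=\{|\xi-e_k|\le\frac12\}$, and integrate over $h'$. The $\xi$-derivatives are combinations of Lie derivatives of $W$, with bounded coefficients independent of $h'$. Hence
$$I_{k-1}(W,W)\ll\sum_EI_k(EW,EW),$$
where $E$ runs over a fixed finite subset of the enveloping algebra. Descending induction and Cauchy–Schwarz give $|I_k(W,W')|\ll\|W\|_d\|W'\|_d$ for all $k$. The case $k=0$ is the first assertion. It also follows that $J$ is integrable, and that on $B$ it is continuous and $O(\|W\|_d\|W'\|_d)$.

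Let $V_{k+1}\cong\mathbb R^k$ be the subgroup of $U$ whose off-diagonal entries lie in column $k+1$. If $v\in V_{k+1}$ and $h\in G_k$ has last row $\xi$, then $W(hv)=e(\xi\cdot v)W(h)$. Therefore
$$I_k(\pi(v)W,W')=\int J(\xi)e(\xi\cdot v)\,d\xi.$$
Consequently
$$\int_{V_{k+1}}I_k(\pi(v)W,W')\overline{\psi(v)}\prod_i\alpha(v_i/R)\,dv\tag{5}$$
is the integral of $J$ against an approximate identity at $e_k$. For $R$ larger than a fixed constant, this approximate identity is supported in $B$. So (5) is $O(\|W\|_d\|W'\|_d)$ and tends to $I_{k-1}(W,W')$.

Write $u=v_n\cdots v_2$ with $v_j\in V_j$. The $j$th columns of $u$ and $v_j$ agree. Apply the statement about (5) for $k=n-1,\dots,1$, with $\pi(v_k\cdots v_2)W$ in place of $W$. The Sobolev norm of this vector is at most $\|W\|_d$ times a fixed polynomial in $v_2,\dots,v_k$, and $\alpha$ is Schwartz. Dominated convergence gives (4).

At each stage, the expression whose limit is taken is $O(\|W\|_d\|W'\|_d)$, with a constant depending only on the $R_j$ still held fixed. Dominated convergence gives the last assertion. ∎

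### 2.2 Construction of $K_\pi$

For a unitary character $\chi$ of $U$, let $\mathcal D(\chi)$ be the space of smooth functions $F$ on $G$ that satisfy $F(ug)=\chi(u)F(g)$ and have compact support modulo $U$. The norm $\|F\|_{C^d}$ is taken with respect to left-invariant derivatives.

Let $F\in\mathcal D(\psi)$. Multiplying $F$ by a fixed bump function in the Iwasawa $U$-coordinate gives $\phi\in C_c^\infty(G)$ with
$$F(g)=\int_U\phi(ug)\overline{\psi(u)}\,du.$$
For $F$ supported in a fixed compact set modulo $U$, Lemma 6 gives, uniformly in $\pi$,
$$\int_{U\backslash G}W\overline F\,dg=(\pi(\bar\phi)W)(1)\ll\|\pi(\bar\phi)W\|_d\ll\|F\|_{C^d}\|W\|.\tag{6}$$
The left side therefore equals $\langle W,F_\pi\rangle$ for a unique vector $F_\pi$. The map $F\mapsto F_\pi$ is continuous and $G$-equivariant. Hence $F_\pi$ is smooth, and
$$|F_\pi(1)|\ll\|F\|_{C^d}\quad\text{uniformly in }\pi.\tag{7}$$

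Now suppose $F$ is supported in $\Omega$, and put
$$O_F(y)=\int_UF(ywu)\overline{\psi(u)}\,du.$$
Every $f\in C_c^\infty(Y)$ is of this form: take $F(uywu')=\psi(uu')f(y)\beta(u')$, with $\beta\in C_c^\infty(U)$ of integral $1$.

The distribution $F\mapsto F_\pi(1)$ on $U\backslash\Omega\cong Y\times U$ transforms by $\psi$ under right translation by $U$. So it equals $k_\pi(O_F)$ for a distribution $k_\pi$ on $Y$.

We now argue as in [Ba1]. The Casimir element is
$$\mathcal C=\mathcal C_0+2\sum_{i<j}E_{ij}E_{ji},$$
where $\mathcal C_0$ is a polynomial in the $E_{ii}$ with leading part $\sum E_{ii}^2$. The function $g\mapsto\int_UF(gu)\overline{\psi(u)}\,du$ on $\Omega$ is $\psi$-equivariant on both sides. As $\mathcal C$ is bi-invariant, at $g=yw$ it may be applied between $y$ and $w$. Moving $E_{ij}$ to the left and $E_{ji}$ to the right gives
$$O_{\mathcal CF}=\mathcal HO_F,\qquad \mathcal H=\mathcal C_0+\text{const}\cdot\sum y_i.$$

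Hence $\mathcal H^tk_\pi=\lambda_\pi k_\pi$. The operator $\mathcal H$ is elliptic with analytic coefficients, so $k_\pi$ is analytic. We define $K_\pi$ by
$$F_\pi(1)=\int_YO_F\,\overline{K_\pi}\,dy\qquad(\operatorname{supp}F\subset\Omega).\tag{8}$$

By (7), the $k_\pi$ are locally uniformly bounded in a fixed negative Sobolev norm. Each use of the interior elliptic estimate gains two derivatives at the cost of a factor $O(1+|\lambda_\pi|)$. This proves the stated bound for $K_\pi$.

### 2.3 The kernel formula

Replacing $W_\pi$ by $\pi(g)W_\pi$, we may assume $g=1$. Apply Lemma 6 to the triples $(\pi,W_\pi,F_\pi)$ and use (8). For every $F\in\mathcal D(\psi)$ supported in $\Omega$, this gives
$$\int_U^*\Big(\int_{U\backslash G}W(xu)\overline{F(x)}\,dx\Big)\overline{\psi(u)}\,du=\int W_\pi(1)\Big(\int_YK_\pi\overline{O_F}\,dy\Big)d\nu(\pi).\tag{9}$$

Under the convergence hypothesis of (a), Fubini's theorem turns the left side into $\int_YO_W\overline{O_F}\,dy$, and $O_W$ is continuous. On the right, applying Lemma 6 to $\mathcal C^jW_\pi$ shows that $(1+|\lambda_\pi|)^A|W_\pi(1)|\ll\|W_\pi\|_d$. Thus $\int K_\pi(y)W_\pi(1)\,d\nu$ converges absolutely and is continuous in $y$. Since $O_F$ is arbitrary, (a) follows.

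### 2.4 The expansion

Choose $F$ supported in $\Omega$ with $O_F=f$, and take $\phi$ as in §2.2. All irreducible tempered representations of $G$ are generic. Harish-Chandra's Plancherel theorem reads
$$\phi(g)=\int\sum_W\langle\pi(g)W,\pi(\bar\phi)W\rangle\,d\mu(\pi),$$
where $W$ runs over an orthonormal basis of $\mathbf K$-isotypic vectors.

For every $d$, we have
$$\int\sum_W\|W\|_d\|\pi(\bar\phi)W\|_d\,d\mu<\infty.$$
Indeed, the first factor grows polynomially in the $\mathbf K$-type and the infinitesimal character, while the second decays rapidly in both. Each type $\tau$ occurs at most $\dim\tau$ times, and $\mu$ has polynomial growth.

Replace $g$ by $ug$ and apply Lemma 6. Using (6), we obtain
$$F(g)=\int\sum_WW(g)\,\overline{(\pi(\bar\phi)W)(1)}\,d\mu=\int F_\pi(g)\,d\mu(\pi),$$
with $\int\|F_\pi\|_d\,d\mu<\infty$ for all $d$. Part (a) now gives $f(y)=\int K_\pi(y)F_\pi(1)\,d\mu$. By (8), this is (b). ∎

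## 3. Proof of Theorem 2

As in Cogdell–Piatetski-Shapiro [CPS] and [B1], we use a Poincaré series whose kernel is supported in $\Omega$. Choose such an $F\in\mathcal D(\psi)$ with $O_F=\delta^{1/2}f$, and put
$$P(g)=\sum_{\gamma\in U_{\mathbb Z}\backslash\Gamma}F(m\gamma g),\qquad \mathcal P=\int_{U_{\mathbb Z}\backslash U}P(ul^{-1})\overline{\psi_l(u)}\,du.$$
Then $P\in C_c^\infty(\Gamma\backslash G)$, and only $\gamma\in\Omega$ contribute to $\mathcal P$. Unfolding and substituting $u\mapsto l^{-1}ul$ gives
$$\mathcal P=\delta(l)^{-1}\sum_tS(m,l;t)\,O_F(mt\,wl^{-1}w).$$
Since $\delta(wl^{-1}w)=\delta(l)$, this is $\delta^{1/2}(ml^{-1})$ times the left side of Theorem 2.

The spectral expansion $P(g)=\int P_\varpi(g)\,d\varpi$ holds pointwise, and $\int|P_\varpi(g)|\,d\varpi$ is locally bounded. To see this, use the Dixmier–Malliavin theorem to write $P$ as a finite sum of terms $R(\phi)P'$. Here $R$ is right translation, $\phi\in C_c^\infty(G)$ and $P'\in C_c^\infty(\Gamma\backslash G)$. Each value $(R(\phi)P')(g)$ is the inner product of $P'$ with a compactly supported function whose norm is locally bounded in $g$. Parseval's identity and Cauchy–Schwarz give the claim.

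Unfolding shows that $P_\varpi=0$ for nongeneric $\varpi$. For generic $\varpi$, unfolding and (3) give
$$\langle P,\varphi\rangle=\overline{\rho_\varpi(m)}\,\delta^{1/2}(m)\langle F_\varpi,W_\varphi\rangle.$$
So $P_\varpi$ corresponds to the vector $\overline{\rho_\varpi(m)}\delta^{1/2}(m)F_\varpi$ of $\mathcal W(\varpi)$. Applying (3) again,
$$\mathcal P=\delta^{1/2}(ml^{-1})\int\overline{\rho_\varpi(m)}\rho_\varpi(l)F_\varpi(1)\,d\varpi.$$
Equation (8) finishes the proof. ∎

## 4. Sums of Kloosterman sums as matrix coefficients

In §4.1 and §4.2 we also allow $G=SL_2(\mathbb R)$. In that case $\Gamma=SL_2(\mathbb Z)$, $\mathbf K=SO(2)$ and $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, while $\delta$ is the modulus character and $d^\times y$ is a Haar measure on the diagonal group. An element of $Y^+$ is *dominant* if its diagonal entries are nonincreasing.

### 4.1 An exact identity

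Let $\chi,\chi'$ be unitary characters of $U$ that are trivial on $U_{\mathbb Z}$. Let $f\in C_c^\infty(Y)$, and let $X$ be dominant. Then $a=w^{-1}X^{-1}w$ is also dominant. Define
$$H(utwu')=\chi(u)f(Xt)\chi'(u'),\qquad H=0\text{ outside }\Omega.$$

Let $\Lambda\subset\Gamma$ have finite index, and let $\sigma\in G$ normalize $\Lambda$. Let $\omega,\omega'$ be functions of modulus $1$ on $U_{\mathbb Z}\backslash\Gamma/\Lambda$. On $\Lambda\backslash G$, put
$$P_{\omega,F}(x)=\sum_{\gamma\in U_{\mathbb Z}\backslash\Gamma}\omega(\gamma)F(\gamma x),\qquad P^\sigma(x)=P(\sigma^{-1}x).$$
If $F$ is supported in a fixed compact set modulo $U$, the number of nonzero terms is bounded uniformly in $x$. Hence
$$\|P_{\omega,F}\|_d\ll[\Gamma:\Lambda]^{1/2}\|F\|_{C^d}.\tag{10}$$

**Proposition 7.** There are $F_j\in\mathcal D(\chi)$ and $F_j'\in\mathcal D(\chi')$, independent of $\Lambda,\sigma,\omega,\omega'$, such that
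$$\sum_{(\gamma,\gamma')}\omega(\gamma)\overline{\omega'(\gamma')}H(\gamma\sigma\gamma'^{-1})=\delta(a)\sum_j\big\langle P_{\omega,F_j},R(a)P^\sigma_{\omega',F_j'}\big\rangle_{\Lambda\backslash G}.\tag{11}$$
The left sum is over $(U_{\mathbb Z}\backslash\Gamma)^2$ modulo $(\gamma,\gamma')\sim(\gamma\lambda,\gamma'\sigma^{-1}\lambda\sigma)$, $\lambda\in\Lambda$.

Uniformly in $X$, and for $f$ in a bounded subset of $C_c^\infty(Y)$, all $F_j,F_j'$ are supported in one compact set modulo $U$, and for every $d$,
$$\sum_j\|F_j\|_{C^d}\|F_j'\|_{C^d}\ll_d1.\tag{12}$$

*Proof.* Fix $\beta\in C_c^\infty(U\times Y\times\bar U)$ with $\int\beta\,dv\,d^\times y\,d\bar u=1$. For
$$g=u_1y_1wv\,(a\bar ua^{-1}),\qquad g'=u_2y_2\bar u,$$
with $u_1,u_2,v\in U$, $y_1,y_2\in Y$ and $\bar u\in\bar U$, set
$$\Phi(g,g')=\chi(u_1)\overline{\chi'(u_2)}\;f(y_1wy_2^{-1}w^{-1})\;\chi'(y_2a^{-1}vay_2^{-1})\;\beta(v,y_2,\bar u).$$
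These are coordinates on an open subset of $G\times G$, and we put $\Phi=0$ elsewhere.

The element $a$ enters only through the maps $\bar u\mapsto a\bar ua^{-1}$ and $v\mapsto a^{-1}va$. Since $a$ is dominant, both maps multiply matrix entries by numbers in $(0,1]$. Thus $\Phi$ is smooth, is supported in a fixed compact set modulo $U\times U$, and has derivatives bounded uniformly in $a$.

The function $\Phi$ has two further properties.

(i) *If $\Phi(g,g')\ne0$, then $gag'^{-1}\in\Omega$.* Indeed, $gag'^{-1}=u_1y_1wv\,ay_2^{-1}u_2^{-1}$.

(ii) *For $\gamma\in\Omega$, we have $\delta(a)\int_G\Phi(\gamma x,xa)\,dx=H(\gamma)$.* Both sides transform in the same way under $U\times U$, so assume $\gamma=tw$. Write $xa=u_2y_2\bar u$. Since $wa^{-1}w^{-1}=X$, the coordinates of $g=\gamma x$ are
$$u_1=1,\qquad y_1=Xt\,wy_2w^{-1},\qquad v=ay_2^{-1}u_2y_2a^{-1}.$$
The two values of $\chi'$ cancel, and $\Phi(\gamma x,xa)=f(Xt)\beta(v,y_2,\bar u)$. Moreover
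$$dx=\delta(y_2)^{-1}du_2\,d^\times y_2\,d\bar u=\delta(a)^{-1}dv\,d^\times y_2\,d\bar u.$$
This proves (ii).

Next we separate the variables. Identify $U\backslash G$ with $Y^+\times\mathbf K$, and regard a large fixed box in the coordinates $\log y_i$ as a torus $\mathbb T$. Expand $\Phi$ in its first variable in Laplace eigenfunctions on $\mathbb T\times\mathbf K$. Multiply by a fixed cutoff, supported inside the box and equal to $1$ on the support of $\Phi$. This gives
$$\Phi(g,g')=\sum_jF_j(g)\overline{F_j'(g')}.$$
The norms $\|F_j\|_{C^d}$ grow polynomially in $j$. By integration by parts, the norms $\|F_j'\|_{C^d}$ decay faster than any power, uniformly in $a$. This proves (12).

The right side of (11) now equals
$$\delta(a)\int_{\Lambda\backslash G}\sum_{\gamma,\gamma'\in U_{\mathbb Z}\backslash\Gamma}\omega(\gamma)\overline{\omega'(\gamma')}\,\Phi(\gamma x,\gamma'\sigma^{-1}xa)\,dx.$$
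By (i), only pairs with $\gamma\sigma\gamma'^{-1}\in\Omega$ contribute. The group $\Lambda$ acts freely on these pairs, because $U\times U$ acts freely on $\Omega$. Unfolding to $G$ and applying (ii) gives (11). ∎

### 4.2 Decay of matrix coefficients

For $x\in\mathbb R^n$ with $\sum x_i=0$, let $\Xi_x$ be the positive spherical function with parameter $x$. Thus $\Xi_0$ is Harish-Chandra's function. We use the following standard facts [Kn, Ch. VII].

- The function $x\mapsto\Xi_x(g)$ is convex and permutation invariant, and $\Xi_x(g^{-1})=\Xi_{-x}(g)$.
- A representation induced from a tempered one twisted by the real exponent $x$ has $\mathbf K$-finite coefficients $O(\Xi_x)$.
- For dominant $a$ and nonincreasing $x$,
$$\Xi_x(a)\ll a^x\delta^{-1/2}(a)(1+\log\delta(a))^A.\tag{13}$$

For $s\ge0$, let $[s]\in\mathbb R^n$ have its first $\lfloor n/2\rfloor$ entries equal to $s$, its last $\lfloor n/2\rfloor$ entries equal to $-s$, and middle entry $0$ if $n$ is odd.

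**Lemma 8.** Let $\Pi$ be a direct integral of irreducible unitary representations, each tempered or induced from tempered data with real exponents of modulus at most $s$. Then
$$|\langle\Pi(g)v,v'\rangle|\ll_G\Xi_{[s]}(g)\|v\|_d\|v'\|_d.$$

*Proof.* We use the method of Cowling–Haagerup–Howe [CHH]; see also [Co]. By Cauchy–Schwarz we may assume $\Pi$ is irreducible. Its exponent lies in the convex hull of the permutations of $[s]$. So each $\mathbf K$-finite coefficient is $O(\Xi_{[s]})$, with a constant that may depend on the coefficient.

Let $\kappa$ be a compactly supported measure with $|\kappa|\le\tilde\kappa$, where $\tilde\kappa$ is bi-$\mathbf K$-invariant and compactly supported. Integration against $\Xi_{[s]}$ is multiplicative for convolution of bi-invariant measures, and $\Xi_{[s]}(g^{-1})=\Xi_{[s]}(g)$. The spectral theorem therefore gives
$$\|\Pi(\kappa)\|=\sup_{v\ \mathbf K\text{-finite}}\lim_{N\to\infty}\langle\Pi(\kappa^**\kappa)^Nv,v\rangle^{1/2N}\le\int\Xi_{[s]}\,d\tilde\kappa.$$

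Let $v,v'$ be isotypic unit vectors of types $\tau,\tau'$. Put $c(x)=\langle\Pi(x)v,v'\rangle$, $M=\max_{\mathbf Kg\mathbf K}|c|$ and $b=\dim\tau\dim\tau'$. Let $\kappa_0$ be the bi-invariant probability measure on $\mathbf Kg\mathbf K$. By Schur orthogonality on $\mathbf K\times\mathbf K$,
$$M^2\le b^2\int|c|^2d\kappa_0=b^2\langle\Pi(\bar c\kappa_0)v,v'\rangle\le b^2M\,\Xi_{[s]}(g).$$
So $M\le b^2\Xi_{[s]}(g)$. Now sum over types, using $\sum_\tau(\dim\tau)^2\|v_\tau\|\ll\|v\|_d$. ∎

### 4.3 Proof of Theorem 3

The hypothesis says that $X=t(C)^{-1}$ is dominant. We have
$$a=\operatorname{diag}(C_1,C_2/C_1,\dots,1/C_{n-1}),\qquad\delta(a)=D^2,\qquad a^{[\theta]}=(C_{\lfloor n/2\rfloor}C_{\lceil n/2\rceil})^\theta.$$
Define $f$ on $\varepsilon Y^+$ by $f(\varepsilon t(z))=h(z)/(z_1\cdots z_{n-1})$, and put $f=0$ elsewhere. Apply Proposition 7 with $\chi=\psi_m$, $\chi'=\psi_l$, $\Lambda=\Gamma$, $\sigma=1$ and $\omega=\omega'=1$.

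The classes of pairs are the double cosets $U_{\mathbb Z}\backslash\Gamma/U_{\mathbb Z}$, so the left side of (11) is $D\,\Sigma_h(C)$. As in §3, the Poincaré series lie in the generic spectrum. Lemma 8, together with (10), (12) and (13), gives
$$D\,\Sigma_h(C)\ll D^2\,\Xi_{[\theta]}(a)\ll D\,a^{[\theta]}(\log2D)^A.$$

For the last inequality of the theorem, put $k=\lfloor n/2\rfloor$. Log-concavity gives $C_i\ge C_k^{i/k}$ and $C_{n-i}\ge C_{n-k}^{i/k}$ for $i\le k$. Multiplying over the distinct indices gives $D\ge(C_kC_{n-k})^{\lceil n/2\rceil/2}$. ∎

## 5. Distant moduli on GL(3)

We show that fixing one modulus $q$ leaves a sum of the form (11) for $\Gamma_1(q)\subset SL_2(\mathbb R)$. No coprimality between the moduli is needed.

Other reductions to $GL(2)$ sums appear in [BBu] and [KN]. For the terms with coprime moduli, the theorem of Blomer–Milićević [BMi] leads to a bound of the shape $q^{1/2}C^{7/32+\epsilon}$. That would not suffice for Theorem 4(b), which needs the density estimate in Lemma 9.

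### 5.1 Fixing one modulus

Write an element of $SL_3(\mathbb Z)$ with lower left entry $q\neq0$ as
$$\begin{pmatrix}\mathbf a&B\\q&\mathbf b\end{pmatrix}=\begin{pmatrix}I&\mathbf a/q\\0&1\end{pmatrix}\begin{pmatrix}0&M/q\\q&0\end{pmatrix}\begin{pmatrix}1&\mathbf b/q\\0&I\end{pmatrix},\qquad M=qB-\mathbf a\mathbf b.$$
Here $\mathbf a=(a_1,a_2)^T$ is a column and $\mathbf b=(b_1,b_2)$ is a row. The determinant condition is $\det M=q$, and the two moduli are $|q|$ and $|M_{21}|$.

Left multiplication by a diagonal sign matrix changes $\varepsilon$ arbitrarily and only changes signs in $m$. We may therefore assume that $S(q,c)$ runs over matrices with lower left entry $q>0$ and $M_{21}=c>0$. Inserting the Bruhat decomposition of $M$ shows that the summand is
$$e\Big(\frac{m_1a_2+l_2b_1}{q}\Big)\,e\Big(\frac{m_2M_{11}+l_1M_{22}}{M_{21}}\Big).\tag{14}$$

The last-column subgroup of $U_{\mathbb Z}$, acting on the left, translates $\mathbf a$ by $q\mathbb Z^2$. The first-row subgroup, acting on the right, translates $\mathbf b$ by $q\mathbb Z^2$. Both fix $M$. The quotient by these two subgroups is
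$$\mathcal T_q=\{(M,\mathbf a,\mathbf b):\ M\in M_2(\mathbb Z),\ \det M=q,\ \ \mathbf a,\mathbf b\bmod q,\ \ M\equiv-\mathbf a\mathbf b\ (\mathrm{mod}\ q)\}.$$

Until the end of the proof of Theorem 4(a), $G$, $\Gamma$ and $U$ refer to $SL_2$. The group $\Gamma^2$ acts on $\mathcal T_q$ by
$$(M,\mathbf a,\mathbf b)\mapsto(\gamma M\gamma'^{-1},\gamma\mathbf a,\mathbf b\gamma'^{-1}).$$
The sum $S(q,c)$ is the sum of (14) over the $U_{\mathbb Z}^2$-orbits with $M_{21}=c$.

Put $M_q=\left(\begin{smallmatrix}0&-1\\q&0\end{smallmatrix}\right)$, $\sigma=M_q/\sqrt q$ and $\Lambda=\Gamma_1(q)$. Then $\sigma$ normalizes $\Lambda$, and $\Lambda$ is the stabilizer modulo $q$ of both $(1,0)^T$ and $(0,1)$.

*The action on $\mathcal T_q$ is transitive.* The vectors $\mathbf a,\mathbf b$ are primitive modulo $q$, because they come from a column and a row of a unimodular matrix. Move them to $(1,0)^T$ and $(0,1)$. Then $M\equiv M_q\pmod q$, and
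$$MM_q^{-1}=\begin{pmatrix}-M_{12}&M_{11}/q\\-M_{22}&M_{21}/q\end{pmatrix}\in\Lambda.$$
So every point is equivalent to $(M_q,(1,0)^T,(0,1))$. The stabilizer of this point is $\{(\lambda,\sigma^{-1}\lambda\sigma):\lambda\in\Lambda\}$.

The translate of this point by $(\gamma,\gamma')$ has $M=\sqrt q\,\gamma\sigma\gamma'^{-1}$, $a_2=\gamma_{21}$ and $b_1=-\gamma'_{21}$. Put
$$\omega_r(\gamma)=e(r\gamma_{21}/q),\qquad \psi_k\begin{pmatrix}1&x\\0&1\end{pmatrix}=e(kx),\qquad a_T=\operatorname{diag}(T^{1/2},T^{-1/2}),$$
and $Z=C^2/q\ge1$.

Apply Proposition 7 with $X=a=a_Z$, $\chi=\psi_{m_2}$ and $\chi'=\psi_{l_1}$. Take $f(\operatorname{diag}(z^{-1},z))=h(z)/z$ for $z>0$, and $f=0$ for $z<0$. By (14),
$$C\sum_c\frac{S(q,c)}ch\Big(\frac cC\Big)=Z\sum_j\big\langle P_{\omega_{m_1},F_j},R(a_Z)P^\sigma_{\omega_{l_2},F_j'}\big\rangle_{\Lambda\backslash G}.\tag{15}$$

### 5.2 The exceptional spectrum

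The space $L^2(\Lambda\backslash G)$ is the sum of the constants, a tempered representation, and finitely many cuspidal complementary series $\pi_i$. The Laplace eigenvalue of $\pi_i$ is $\frac14-s_i^2$, where $0<s_i\le7/64$ by Kim–Sarnak [KS].

The following estimate uses the classical density argument. Its exponent matches Humphries' density theorem for $\Gamma_1(q)$ [H].

**Lemma 9.** Fix nonzero integers $r,k$. Let $F\in\mathcal D(\psi_k)$ be supported in a fixed compact set modulo $U$, and let $P^{(i)}$ be the projection of $P_{\omega_r,F}$ to $\pi_i$. Then
$$\sum_iq^{6s_i}\|P^{(i)}\|^2\ll_\epsilon q^{2+\epsilon}\|F\|_{C^d}^2.$$

*Proof.* **Step 1: reduction to one spherical series.** Unfolding gives
$$\langle\varphi,P_{\omega_r,F}\rangle=\int_{U_{\mathbb Z}\backslash G}\Big(\sum_{\gamma\in\Gamma/\Lambda}\overline{\omega_r(\gamma)}\varphi(\gamma^{-1}g)\Big)\overline{F(g)}\,dg.\tag{16}$$
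The representation $\pi_i$ is the pullback of a spherical complementary series of $PGL_2(\mathbb R)$. For $\varphi\in\pi_i$, uniqueness of Whittaker functionals shows that the $\psi_k$-coefficient of the bracket is $\rho_iW_\varphi(\operatorname{diag}(k,1)g)$. Here $\rho_i$ is a scalar and $\varphi\mapsto W_\varphi$ is an isometry onto the Whittaker model. The estimate (6) gives
$$\|P^{(i)}\|\ll|\rho_i|\,\|F\|_{C^d}.$$

Let $\varphi_i\in\pi_i$ be a spherical unit vector. Then
$$W_{\varphi_i}(\operatorname{diag}(y,1))=\beta_i|y|^{1/2}K_{s_i}(2\pi|y|),$$
where $K_s>0$ is the classical Bessel function. We have $|\beta_i|\asymp1$, because $s_i\in[0,7/64]$.

Fix a nonzero right $\mathbf K$-invariant $F_0\in\mathcal D(\psi_k)$ that is nonnegative on $Y^+$, and put $P_0=P_{\omega_r,F_0}$. Then $|\langle\varphi_i,P_0\rangle|\asymp|\rho_i|$. For $T\ge1$ and $0\le s\le\frac12$,
$$\Xi_{[s]}(a_T)=\frac1{2\pi}\int_0^{2\pi}(T\cos^2x+T^{-1}\sin^2x)^{s-1/2}dx\ge T^{s-1/2}.$$

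Take $T=q^6$ and expand $\langle P_0,R(a_T)P_0\rangle$ spectrally. The series $P_0$ is spherical and orthogonal to the constants, and $\|P_0\|^2\ll q^2$ by (10). So the tempered part is $O(q^2\Xi_0(a_T))$, and
$$\sum_iT^{s_i}|\rho_i|^2\ll T^{1/2}|\langle P_0,R(a_T)P_0\rangle|+q^{2+\epsilon}.\tag{17}$$

**Step 2: unfolding.** By (16),
$$\langle P_0,R(a_T)P_0\rangle=\int_{U_{\mathbb Z}\backslash G}\sum_{\gamma\in U_{\mathbb Z}\backslash\Gamma}\kappa(\gamma)F_0(\gamma g)\overline{F_0(ga_T)}\,dg,$$
where $\kappa(\gamma)=\sum_{\gamma'\in\Gamma/\Lambda}\omega_r(\gamma\gamma')\overline{\omega_r(\gamma')}$.

The first column identifies $\Gamma/\Lambda$ with the primitive vectors modulo $q$. Let $\gamma$ have bottom row $(c,x)$, and write $b'=b/\gcd(b,r)$. Möbius inversion gives
$$\kappa(\gamma)=\sum_{\mathbf a\ \rm primitive}e\Big(\frac{r(ca_1+(x-1)a_2)}q\Big)=\sum_{b\mid q}\mu(q/b)\,b^2\,\mathbf 1\big[c\equiv0,\ x\equiv1\ (\mathrm{mod}\ b')\big].$$

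On the support of $F_0$, the bottom row has length $\asymp1$. Let $v$ be the bottom row of $g$, and write the top row as $v^\perp/|v|^2+\tau v$. Haar measure is a constant multiple of $dv\,d\tau$. The condition $F_0(ga_T)\ne0$ forces $v_1\ll T^{-1/2}$ and $v_2\ll T^{1/2}$. Hence the two terms with $c=0$ contribute $O(q^2T^{-1/2})$.

For $c\ne0$, the double cosets are indexed by the invertible classes $x\bmod c$. Each contributes $\kappa(\gamma)e(k(x+\bar x)/c)J(c)$, where
$$J(c)=\int_GF_0\Big(\begin{pmatrix}0&-1/c\\c&0\end{pmatrix}g\Big)\overline{F_0(ga_T)}\,dg.$$
In this integral the top row of $g$ has length $\ll1/|c|$. Thus $|v|\gg|c|\ge1$ and $\tau\ll1/(|c||v|)$. It follows that $J(c)=0$ unless $c\ll T^{1/2}$, and that
$$J(c)\ll\frac{T^{-1/2}}{|c|}\int_{|v_2|\ll T^{1/2}}\frac{dv_2}{1+|v_2|}\ll\frac{\log2T}{|c|\,T^{1/2}}.$$

**Step 3: Weil's bound.** Write $|c|=b'c'c''$, with $c'\mid b'^\infty$ and $\gcd(c'',b')=1$. Apply the Chinese remainder theorem, the trivial bound modulo $b'c'$, and Weil's bound modulo $c''$. This gives
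$$\sum_{\substack{x\bmod c,\ \gcd(x,c)=1\\x\equiv1\ (\mathrm{mod}\ b')}}e\Big(\frac{k(x+\bar x)}c\Big)\ll c'\,c''^{\,1/2+\epsilon}.$$
We have $b'\asymp b$ and $\sum_{c'\mid b'^\infty}c'^{-1/2}\ll q^\epsilon$. Therefore
$$T^{1/2}|\langle P_0,R(a_T)P_0\rangle|\ll q^2+q^\epsilon\sum_{b\mid q}b\sum_{c'\mid b'^\infty}\Big(\frac{T^{1/2}}{bc'}\Big)^{1/2}\ll q^2+q^{1/2+\epsilon}T^{1/4}.$$
Since $T=q^6$, this is $O(q^{2+\epsilon})$. Insert it in (17). ∎

### 5.3 Proof of Theorem 4

**(a)** The series in (15) are orthogonal to the constants. The map $P\mapsto P^\sigma$ is unitary and commutes with $G$. It therefore preserves Sobolev norms, the tempered part, and each complementary isotypic component.

Apply Lemma 8 and (13) to each of these components. For $P=P_{\omega_{m_1},F_j}$ and $P'=P_{\omega_{l_2},F_j'}$, we get
$$|\langle P,R(a_Z)P'^\sigma\rangle|\ll Z^{-1/2+\epsilon}\Big(\|P\|_d\|P'\|_d+\sum_sZ^s\|P_s\|_d\|P'_s\|_d\Big),$$
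where $P_s$ is the projection of $P$ to $\bigoplus_{s_i=s}\pi_i$.

Derivatives of $P_{\omega,F}$ are the series attached to the derivatives of $F$. So Lemma 9 also holds for Sobolev norms, after increasing the order of the norm on $F$. Moreover,
$$Z^s\le q^{6s}(1+Z/q^6)^{7/64}.$$
By Cauchy–Schwarz, Lemma 9, (10) and (12), the right side of (15) is
$$\ll(qZ)^\epsilon Z^{1/2}q^2(1+Z/q^6)^{7/64}.$$
Substituting $Z=C^2/q$ and dividing by $qC$ proves (a).

**(b)** The automorphism $\gamma\mapsto w\,{}^t\gamma^{-1}w$ of $SL_3(\mathbb Z)$ interchanges the two moduli. It changes $m$ and $l$ only by order and signs. So we may assume $C_1\le C_2$.

If $C_2\le C_1^{7/2}$, then $C_2/C_1^2\le(C_1C_2)^{1/3}$, and (1) gives the result.

If $C_2>C_1^{7/2}$, apply (a) to each $q\asymp C_1$, with the weight $h(q/C_1,\cdot)$. The condition $C_2\ge\sqrt q$ holds unless $C_2$ is bounded, in which case the claim is trivial. Since $7/64<1/6$,
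$$\Sigma_h(C)\ll D^\epsilon C_1^{3/2}\Big(\frac{C_2^2}{C_1^7}\Big)^{1/6}=D^{1/3+\epsilon}.\qquad∎$$

### 5.4 Proof of Corollary 5

By the Banach–Steinhaus theorem, for $h$ supported in a fixed compact set, the constant in Theorem 4(b) is $O(\|h\|_{C^N})$ for some $N$. Apply a smooth dyadic partition of unity in $c_1$ and $c_2$. This writes the zeta function as a series of entire functions of size
$$O\big(C_1^{5/14+\epsilon-\operatorname{Re}z_1}\,C_2^{5/14+\epsilon-\operatorname{Re}z_2}\big),$$
locally uniformly in $z$. The series converges normally in the stated region.

For the sharp cutoff, we may assume $C_i\in\frac12+\mathbb N$. For $0<\Delta\le1$, smooth each cutoff over the interval $[C_i,(1+\Delta)C_i]$. This interval contains $O(\Delta C_i)$ integers, so by (2) the smoothing error is $O(\Delta D^{1/2+\epsilon})$.

By a dyadic partition and Theorem 4(b), the smoothed sum is $O(\Delta^{-N}D^{2/5})$ for some $N$. Taking $\Delta=D^{-1/(10N+10)}$ proves the claim. ∎

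## References

[Ba1] E. M. Baruch, *On Bessel distributions for quasi-split groups*, Trans. Amer. Math. Soc. 353 (2001).

[Ba2] E. M. Baruch, *A proof of Kirillov's conjecture*, Ann. of Math. 158 (2003).

[BP] R. Beuzart-Plessis, *Multiplicities and Plancherel formula for the space of nondegenerate Hermitian matrices*, arXiv:2008.05036.

[BBr] V. Blomer, F. Brumley, *On the Ramanujan conjecture over number fields*, Ann. of Math. 174 (2011).

[BBu] V. Blomer, J. Buttcane, *Global decomposition of GL(3) Kloosterman sums and the spectral large sieve*, arXiv:1512.01152.

[BMa] V. Blomer, S. H. Man, *Bounds for Kloosterman sums on GL(n)*, Math. Ann. 390 (2024).

[BMi] V. Blomer, D. Milićević, *Kloosterman sums in residue classes*, arXiv:1410.4538.

[B1] J. Buttcane, *The arithmetic Kuznetsov formula on GL(3), II: The general case*, arXiv:1909.09232.

[B2] J. Buttcane, *Bessel functions on GL(n), I*, arXiv:2301.06934.

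[B3] J. Buttcane, *Bessel functions on GL(n), II: The case n = 4*, arXiv:2503.17858.

[CPS] J. Cogdell, I. Piatetski-Shapiro, *The Arithmetic and Spectral Analysis of Poincaré Series*, Academic Press, 1990.

[Co] M. Cowling, *Decay estimates for matrix coefficients of unitary representations of semisimple Lie groups*, J. Funct. Anal. (2023).

[CHH] M. Cowling, U. Haagerup, R. Howe, *Almost L² matrix coefficients*, J. Reine Angew. Math. 387 (1988).

[DR] R. Dąbrowski, M. Reeder, *Kloosterman sets in reductive groups*, J. Number Theory 73 (1998).

[H] P. Humphries, *Density theorems for exceptional eigenvalues for congruence subgroups*, Algebra Number Theory 12 (2018).

[JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).

[J] S. Jana, *Applications of analytic newvectors for GL(n)*, arXiv:2001.09640.

[Ki] D. Kim, *Integral representations for Bessel functions on GL(n,ℝ)*, arXiv:2612.04101.

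[KS] H. Kim, P. Sarnak, Appendix 2 to H. Kim, *Functoriality for the exterior square of GL₄ and the symmetric fourth of GL₂*, J. Amer. Math. Soc. 16 (2003).

[KN] E. M. Kıral, M. Nakasuji, *Parametrization of Kloosterman sets and SL₃-Kloosterman sums*, arXiv:2001.01936.

[Kn] A. Knapp, *Representation Theory of Semisimple Groups*, Princeton University Press, 1986.

[LM] E. Lapid, Z. Mao, *A conjecture on Whittaker–Fourier coefficients of cusp forms*, J. Number Theory 146 (2015).

[L] J. Linn, *Bounds for Kloosterman sums for GLₙ*, arXiv:2412.04976.

[MS] W. Müller, B. Speh, *Absolute convergence of the spectral side of the Arthur trace formula for GLₙ*, Geom. Funct. Anal. 14 (2004).

[St] G. Stevens, *Poincaré series on GL(r) and Kloostermann sums*, Math. Ann. 277 (1987).

[Y] Y. Ye, *A Kuznetsov formula for Kloosterman sums on GLₙ*, Ramanujan J. 4 (2000).
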